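\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=3cm]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PGL}{PGL}

\newtheorem{Satz}{Theorem}[section]
\newtheorem{Prop}[Satz]{Proposition}
\newtheorem{Lem}[Satz]{Lemma}
\newtheorem{Kor}[Satz]{Corollary}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{Def}[Satz]{Definition}
\newtheorem{Ex}[Satz]{Example}
\newtheorem{Rem}[Satz]{Remark}

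\title{Semistable reduction via tame covers\\ with four branch points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Let $Y$ be a smooth projective curve over a number field and let $p$ be a prime. The aim of this paper is to decide whether the semistable reduction of $Y$ at $p$, however wild, can always be obtained from a \emph{tame} cover $\phi\colon Y\to\PP^1$. For odd $p$ we show that it can, and that four branch points are enough. For $p=2$ we show that it cannot.

Here a cover is tame at a $p$-adic place if the induced map of Berkovich curves has tame extensions of completed residue fields at all points. For such a cover, semistable reduction presents no difficulty. One takes a semistable model of $\PP^1$ that separates the branch points and normalizes it in the function field of $Y$. Covers of degree less than $p$ are tame. For a cover of degree at least $p$, the recipe may miss every component of positive genus.

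\textbf{Previous work}. The tame recipe is due to Liu and Lorenzini (\cite{LL}) for Galois covers of order prime to $p$, and to Helminck (\cite{Hel}) in general. It is the basis of \cite{BW} and \cite{DDMM}. Work on the wild case usually starts from a given cover or embedding and searches for the missing components. See \cite{LM} for $p$-cyclic covers, \cite{CTT} and Ossen's thesis \cite{Oss} for arbitrary covers of degree $p$, and \cite{SSW} for plane quartics. At the end of \cite[Section 5.6]{Oss}, Ossen reports that for one quartic with wild reduction at $3$, a change of coordinates makes the tame recipe work. He asks whether this can be arranged in other examples. That question is our starting point.

Over an algebraically closed field of characteristic $p$, every curve has a tamely ramified map to $\PP^1$. This was shown by Fulton (\cite{Ful}) for odd $p$ and by Sugiyama and Yasuda (\cite{SY}) for $p=2$. Over $\overline{\F}_p$ one can then reduce to three branch points (\cite{Sai}, see also \cite{KLW}). Lifting such a map produces a tame cover in characteristic $0$, but one has no control over which lift of the curve appears. In the other direction, Belyi's theorem (\cite{Bel}) gives every curve over $\Qb$ a map with three branch points. It has been refined so as to control the images of given points (\cite{Moc}, \cite{SZ}) and the ramification indices (\cite{BR}). These refinements say nothing about tameness at a given prime. Indeed, a Belyi map is necessarily wild wherever the curve has bad stable reduction; compare \cite{Zap}.

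\textbf{The method}. We build $\phi$ as a composite of tame maps. The first of them folds a semistable model of $Y$ onto a tree with a single edge. The second, found by interpolation, sends all branch points that are ramified at $p$ to one point. The remaining branch points form a divisor that is \'etale at $p$, and we contract it to $\{0,1,\infty\}$. Belyi's algorithm cannot be used for this, because its maps may be wild and may make points collide modulo $p$. We use maps $(x-u)^am(x)^c$ instead, and exploit that the exponents can be chosen independently modulo $p$ and modulo $q-1$, for $q$ a power of $p$. The first choice governs the ramification of the reduced map. The second governs its values on $\F_q$, and is used to prevent collisions.

\textbf{Outline and results}. Section \ref{sec-tame} collects facts on tame covers. Section \ref{sec-fold} contains the folding and the interpolation, and Section \ref{sec-contract} contains the contraction. In Section \ref{sec-main} we combine them to prove our main result.

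\begin{ThmA}
Let $p$ be an odd prime, let $Y$ be a curve over a number field $K$, and let $D\subset Y(K)$ be finite. There exist a finite extension $L/K$, an element $\lambda\in L^\times$, and a finite morphism $\phi\colon Y_L\to\PP^1_L$ such that:
\begin{enumerate}[(a)]
\item The branch points of $\phi$ and the set $\phi(D)$ lie in $\{0,\lambda,1,\infty\}$.
\item At every place $v$ of $\Qb$ above $p$, the cover $\phi$ is tame and $v(\lambda)>0$.
\end{enumerate}
If $Y$ has a semistable model at the primes of $K$ above $p$, then $L/K$ can be chosen tamely ramified at these primes.
\end{ThmA}

Thus every curve over $\Qb$ has a semistable model that is the normalization of a model of $\PP^1$ with two components. The dual graph, the genera of the components and the thickness of the nodes are determined by four permutations and by $v(\lambda)$. The model is defined over a tame extension of $\Q_p(\lambda)$, so all wild ramification is carried by the number $\lambda$ (Corollary \ref{cor-main}).

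Section \ref{sec-sharp} shows that Theorem A is sharp. Three branch points do not suffice for any curve with bad stable reduction, and the prime $2$ must be excluded even if we allow any number of branch points:

\begin{ThmB}
For every $g\ge1$ there is a curve of genus $g$ over $\Q(\sqrt2)$ that has no tame finite morphism to $\PP^1$ over $\C_2$.
\end{ThmB}

So the theorem of Sugiyama and Yasuda does not extend to Berkovich curves.

Our proof of Theorem A starts from a semistable model and produces covers of very large degree. It is a structure theorem and does not replace the algorithms cited above. Some increase in degree is unavoidable (Example \ref{ex-fermat}). We do not know whether several odd primes can be treated by a single cover.

\section*{Notations and conventions}

\textbf{Curves}. Curves over fields of characteristic $0$ are smooth, projective and geometrically connected. We write $\Br(f)$ for the set of branch points of a cover $f$, so that $\Br(g\circ f)=\Br(g)\cup g(\Br(f))$. We put $\Omega=\{0,1,\infty\}$.

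\textbf{Places}. Except in Definition \ref{def-tame} and Section \ref{sec-sharp}, the prime $p$ is assumed to be odd. A \emph{place} is an extension $v$ to $\Qb$ of the $p$-adic valuation, with $v(p)=1$. The completion is $\C_v$, its valuation ring is $R_v$, and a bar denotes reduction. For a number field $K$, we write $\CO_K$ for the integral closure of $\Z_{(p)}$ in $K$. It is a semilocal principal ideal domain. A finite subset of $\PP^1(\Qb)$ is \emph{separated} if its points have distinct reductions at every place. It is \emph{defined over $K$} if it is stable under $\Gal(\Qb/K)$.

\textbf{The quadratic tower}. We fix fields $\Q=F_0\subset F_1\subset F_2\subset\cdots$, where $F_j$ arises from $F_{j-1}$ by adjoining the square root of a unit of $\CO_{F_{j-1}}$ whose reduction is not a square. Then $p$ is inert in $F_j$, and the residue field $k_j$ has $p^{2^j}$ elements. All places are conjugate over $F_j$. For objects defined over $F_j$ it is therefore enough to check conditions at one place.

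\section{Tame covers}\label{sec-tame}

In this section we recall why tame covers yield semistable models, and we give the criterion by which we will recognize them.

\begin{Def}\label{def-tame}
A finite morphism $\phi\colon Y\to X$ of curves over $\C_v$ is \emph{tame} if $\CH(\eta)/\CH(\phi(\eta))$ is a tame extension of valued fields for every $\eta\in Y^{\mathrm{an}}$. A morphism over $\Qb$ is \emph{tame} if it is tame at every place.
\end{Def}

This is called \emph{residually tame} in \cite{Hel}. Composites of tame morphisms are tame, and so are morphisms of degree less than $p$.

Let $\CX$ be a semistable curve marked by disjoint sections in its smooth locus. A finite morphism $\CY\to\CX$ of semistable curves is a \emph{tame admissible cover} if it is \'etale away from the sections and the nodes, is locally given by $x=t^e$ above a section, and is locally given by $x=t^e$, $x'=t'^e$ above a node. Here $x,x'$ and $t,t'$ are coordinates on the two branches, and all exponents $e$ are prime to $p$. In particular, the nodes of $\CY$ are the points above the nodes of $\CX$.

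\begin{Satz}[{\cite[Theorem 1.1]{Hel}}]\label{thm-helminck}
Let $\phi\colon Y\to\PP^1$ be a tame cover over $\C_v$, unramified outside a finite set $S$. Let $\CX$ be a semistable model of $\PP^1$ on which the points of $S$ specialize to distinct smooth points. Then the normalization $\CY$ of $\CX$ in the function field of $Y$ is semistable, and $\CY\to\CX$ is a tame admissible cover.
\end{Satz}

In loc.\,cit.\ this is phrased in terms of semistable vertex sets and tame coverings of metrized complexes. The local equations come from the description of tame covers of disks and annuli in \cite[Section 6.3]{Ber}.

\begin{Lem}\label{lem-criterion}
Let $\CY$ be a semistable $R_v$-model of a curve $Y$, and let $f\colon\CY\to\PP^1_{R_v}$ be finite and separable on each component of the special fiber. For a closed point $z$ of the special fiber, let $e_z$ be the length at $z$ of the fiber of $f$. Suppose that each $z$ satisfies one of the following:
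\begin{enumerate}[(a)]
\item $e_z\le2$;
\item $z$ is smooth, $p\nmid e_z$, and $z$ is the reduction of a point of $Y$ with ramification index $e_z$.
\end{enumerate}
Then the generic fiber of $f$ is tame.
\end{Lem}

\begin{proof}
The points of $Y^{\mathrm{an}}$ above the Gauss point correspond to the components of the special fiber. Their residue field extensions are separable, with degrees adding up to $\deg f$. Hence the extensions of completed residue fields at these points are unramified.

Every other point lies in the residue class of a closed point $z$. This class is mapped onto an open disk with degree $e_z$. In case (a) the degree is less than $p$. In case (b) the map has the form $t\mapsto t^{e_z}w(t)$ with $w\in R_v[[t]]^\times$. Since $w$ has an $e_z$-th root, the map is isomorphic to $t\mapsto t^{e_z}$, which is tame.
\end{proof}

We will twice use the following dimension count, in the style of \cite[Proposition 8.1]{Ful}.

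\begin{Lem}\label{lem-general}
Let $C$ be a smooth connected projective curve over $\overline{\F}_p$, let $E$ be a divisor of degree at least $2g_C+3$, and let $f_0$ be a rational function. Let $U$ be the complement of the support of $E$ and of the poles of $f_0$. For $f$ in a dense open subset of $f_0+H^0(C,\CO(E))$, the ramification points of $f$ in $U$ have index $2$, and their images are non-zero and pairwise distinct.
\end{Lem}

\begin{proof}
The space $H^0(C,\CO(E))$ surjects onto the functions on any subscheme of $U$ of length at most $4$. For $P\in U$, it is therefore a condition of codimension $2$ that $f-f(P)$ vanish to order $3$ at $P$, and likewise that $f$ vanish to order $2$ at $P$. For $P\ne Q$, it is a condition of codimension $3$ that both points be ramified with $f(P)=f(Q)$. Now let $P$ and $Q$ vary.
\end{proof}

\section{Folding a semistable model}\label{sec-fold}

In this section we construct a tame cover whose branch locus consists of a separated set defined over some $F_j$ and one further point. We begin with a cover for which only two branch points collide.

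\begin{Prop}\label{prop-fold}
Let $Y$ be a curve over a number field $K_0$ with a semistable $\CO_{K_0}$-model, and let $D\subset Y(K_0)$ be finite. There exist a finite extension $K/K_0$ with ramification index $4$ at all primes above $p$, a generator $\pi$ of the Jacobson radical of $\CO_K$, and a tame cover $f_1\colon Y_K\to\PP^1_K$ such that
\[
f_1(D)\subseteq\{\infty\},\qquad \Br(f_1)=\{0,4\pi\}\cup B,
\]
where $B$ is separated and consists of numbers that are units at every place.
\end{Prop}

\begin{proof}
During the proof we freely make extensions of the ground field that are unramified above $p$. In this way the residue fields become as large as we wish, so that we can make general choices on the special fibers.

Resolving the singularities of the given model yields a regular projective semistable model (\cite[Sections 8.3 and 10.3]{Liu}). The points of $D$ specialize to smooth points, which we make distinct by blowing up. We may assume that all components of the special fibers are geometrically irreducible and that all nodes are split. Now adjoin a fourth root $\pi$ of a generator of the Jacobson radical. Call the resulting field $K$ and the base change of the model $\CY$. The completed local ring at a node above a prime $\mathfrak p$ is
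\[
\widehat{\CO}_{K,\mathfrak p}[[t,t']]/(tt'-\pi^4).
\]

Let $H$ be the sum of the closure of $D$ and a general hypersurface section of large degree. It is \'etale over $\CO_K$ and avoids the nodes. If $C$ is the normalization of a component of a special fiber, let $N_C\subset C$ be the preimage of the nodes. We may assume that $\deg(H|_C-N_C)\ge2g_C+3$ for all $C$. Put $M=H^0(\CY,\CO(H))$. The groups $H^1(C,\CO(H|_C-N_C))$ vanish. Hence $M/\pi M$ is the space of sections of $\CO(H)$ on the union of the special fibers, and evaluation at the nodes is surjective on $M/\pi M$, with kernel
\[
\bigoplus_C H^0\big(C,\CO(H|_C-N_C)\big).
\]
Let $\bar f$ be a general element of this kernel. It has simple poles along $H$ and simple zeros along each $N_C$. By Lemma \ref{lem-general}, its ramification points have index $2$ and non-zero images. After scaling the summands by general constants, these images are pairwise distinct on each special fiber.

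At a node $z$, an element $f\in M$ has a unique expansion
\[
f=c_z(f)+\sum_{i\ge1}(a_it^i+b_it'^i).
\]
The linear map $f\mapsto(c_z(f))_z$ is surjective modulo $\pi$, hence modulo every power of $\pi$. Given any integral elements $\gamma_z$, we can therefore lift $\bar f$ to an $f\in M$ with $c_z(f)\equiv\pi^2\gamma_z \pmod{\pi^3}$ for all $z$. This $f$ defines a finite morphism $\CY\to\PP^1_{\CO_K}$ all of whose lengths $e_z$ are at most $2$. It is tame by Lemma \ref{lem-criterion}, and it sends $D$ to $\infty$.

Fix a place $v$. A smooth ramification point of $\bar f$ lifts to exactly one ramification point of $f$. The corresponding branch points are units with distinct reductions. All other ramification points of $f$ lie in the residue annuli $|\pi|^4<|t|<1$ of the nodes. There $a_1$ and $b_1$ are units, and
\[
t\,\frac{df}{dt}=\sum_{i\ge1}i\,(a_it^i-b_it'^i).
\]
One of the terms $a_1t$ and $b_1t'$ dominates unless $|t|=|\pi|^2$. On this circle put $t=\pi^2T$. Then $f/\pi^2$ reduces to $\bar\gamma_z+\bar a_1T+\bar b_1/T$. So each node contributes exactly two branch points $\pi^2\epsilon_z^{\pm}$, where
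\[
\bar\epsilon_z^{\,\pm}=\bar\gamma_z\pm2\big(\bar a_1\bar b_1\big)^{1/2}.
\]
The elements $\bar a_1,\bar b_1$ depend only on $\bar f$. For a general choice of the $\bar\gamma_z$, the following thus holds on each special fiber: the $\bar\epsilon_z^{\,\pm}$ are non-zero, and their inverses are distinct from each other and from the reductions of the unit branch points.

Finally, consider the quadratic map
\[
\psi(x)=\frac{(x+\pi)^2}{x}=x+2\pi+\frac{\pi^2}{x}.
\]
It is tame, fixes $\infty$, and has branch points $0$ and $4\pi$. If $b$ is a unit, then $\psi(b)$ reduces to $\bar b$ and $\psi(\pi^2b)$ reduces to $1/\bar b$. Hence $f_1=\psi\circ f$ and $B=\psi(\Br(f))$ are as required.
\end{proof}

The field $K$ may be wildly ramified over $\Q$, and the points of $B$ may generate this ramification. The next proposition sends all of them to a single point.

\begin{Prop}\label{prop-interpolate}
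Let $K$, $\pi$ and $B$ be as in Proposition \ref{prop-fold}. For large $j$ there exist a unit $c\in\CO_{KF_j}^\times$ and a tame polynomial $h\in\CO_{F_j}[x]$ of degree at least $2$ such that $\{0,\infty\}\cup\Br(h)$ is separated and such that, with $\varpi=4\pi c$,
\[
h(0)=0,\qquad h(\varpi)=\varpi,\qquad h(cb)=\varpi\quad\text{for all } b\in B.
\]
\end{Prop}

\begin{proof}
Let $P\in\CO_K[x]$ be the monic polynomial with set of roots $B$. Put
\[
R_j=\CO_{F_j}\otimes_{\Z_{(p)}}\CO_K,\qquad E_j=R_j[x]/(P),
\]
and let $\xi\in E_j^\times$ be the class of $x$. The algebra $E_j$ is \'etale over $R_j$. Note that $p\in\pi^2\CO_K$.

We claim that for large $j$ there is a $c\in R_j^\times$ with $E_j=\CO_{F_j}[c\xi]$. After extending scalars to $\overline{\F}_p$, the algebra $R_0/\pi^2$ becomes a product of copies of the dual numbers $\overline{\F}_p[\epsilon]$, indexed by $\sigma$, say. The algebra $E_0/\pi^2$ becomes a product of such copies indexed by pairs $(\sigma,i)$. An element generates the latter product if its constant terms are pairwise distinct and its $\epsilon$-terms are non-zero. The constant terms of $\xi$ are non-zero, and they are distinct for fixed $\sigma$. So $c\xi$ is a generator for all $c$ in a dense open subset of the affine space $R_0/\pi^2$. For large $j$ this subset has a $k_j$-point that is a unit. Lift it to $c\in R_j^\times$.

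The ring $\CO_{F_j}[c\xi]$ surjects onto $E_j/\pi^2$. It then contains an element congruent to $\pi$ modulo $\pi^2$, so it surjects onto $E_j/\pi^i$ for all $i$, and in particular onto $E_j/p$. Nakayama's Lemma proves the claim.

Put $\varpi=4\pi c\in R_j$. Let $\mu,\nu\in\CO_{F_j}[x]$ be the characteristic polynomials of $\varpi$ on $R_j$ and of $c\xi$ on $E_j$. Then $\CO_{F_j}[x]/(\nu)\cong E_j$. Moreover $\bar\mu$ is a power of $x$ and $\bar\nu(0)\ne0$. By the Chinese Remainder Theorem, there is an $h_0\in\CO_{F_j}[x]$ with
\[
h_0\equiv x\pmod{x\mu},\qquad h_0(c\xi)=\varpi.
\]
Put $\Delta=x\mu\nu$. Every root of $\bar\Delta$ is a multiple root of $\bar\Delta$ and a simple root of $\bar h_0$. This is clear for the root $0$. For the others, observe that $k_j[x]/(\bar\nu,\bar h_0)=E_j/\pi$ is the largest reduced quotient of $k_j[x]/(\bar\nu)=E_j/p$, and that no local factor of $E_j/p$ is reduced.

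Choose a large integer $d$ prime to $p$. Enlarge $j$, and let $h=h_0+\Delta g$, where $g\in\CO_{F_j}[x]$ has degree $d-\deg\Delta$ and general reduction. Then $\bar h$ has degree $d$ and is unramified at the roots of $\bar\Delta$. By Lemma \ref{lem-general}, it has $d-1$ finite ramification points, of index $2$, with distinct non-zero images. So $h$ is tame by Lemma \ref{lem-criterion}, and $\{0,\infty\}\cup\Br(h)$ is separated.

Now replace $c$ and $\varpi$ by their images in $KF_j$. The identities follow by applying the homomorphisms $E_j\to\Qb$, $\xi\mapsto b$, for $b\in B$.
\end{proof}

\section{Contracting separated sets}\label{sec-contract}

In this section we prove a version of Belyi's contraction argument that is tame at $p$.

\begin{Def}
A non-constant $h\in F_j(x)$ is \emph{good} if it is tame and its reduction $\bar h$ has the same degree as $h$. For finite sets $S,S'\subset\PP^1(\Qb)$, we write $S\to S'$ if there is a good $h$, defined over some $F_j$, with $h(S)\cup\Br(h)\subseteq S'$.
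\end{Def}

Good maps commute with reduction and are closed under composition, so the relation $\to$ is transitive. Elements of $\PGL_2(\CO_{F_j})$ are good. Three points of $\PP^1(F_j)$ that reduce to $0,1,\infty$ can be moved to $0,1,\infty$ by such an element with trivial reduction. We call this \emph{renormalizing}.

\begin{Satz}\label{thm-contract}
Let $S$ be a separated set defined over some $F_j$, with $\infty\in S$ and $|S|\ge3$. Then $S\to\Omega$.
\end{Satz}

We first make $S$ rational over a field $F_J$ whose residue field is large enough for general choices. We then descend the quadratic tower one point at a time. Nearly all maps used have the following form, which generalizes Belyi's $x^a(1-x)^c$. The use of exponents modulo $Q-1$ was suggested by the role of $x^{Q-1}$ in \cite[Th\'eor\`eme 5.6]{Sai}.

\begin{Lem}\label{lem-move}
Let $m\in\CO_{F_j}[x]$ be monic of degree $n\ge1$, let $u\in\CO_{F_j}$, and let $a,c$ be integers with $p\nmid ac(a+nc)$. Put
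\[
h=u+(x-u)^am^c,\qquad N=am+c(x-u)m'.
\]
Suppose that $(x-\bar u)\bar m$ and $\bar N$ are separable. Then:
\begin{enumerate}[(a)]
\item $\bar N$ has degree $n$ and is prime to $(x-\bar u)\bar m$.
\item $h$ is good, and $\Br(h)\subseteq\{u,\infty\}\cup\{h(w)\mid N(w)=0\}$.
\item If $k_j\subseteq\F_Q$, and $a\equiv1$ and $c\equiv0$ modulo $Q-1$, then $\bar h(y)=y$ for every $y\in\F_Q$ that is not a root of $(x-\bar u)\bar m$.
\end{enumerate}
\end{Lem}

\begin{proof}
The leading coefficient of $N$ is $a+nc$. At each root of $(x-\bar u)\bar m$, exactly one of the two summands of $\bar N$ vanishes. This gives (a).

The polynomials $x-\bar u$ and $\bar m$ are coprime, so $\deg\bar h=\deg h$. We have $h'=(x-u)^{a-1}m^{c-1}N$. So $h$ can only ramify at $u$, at the roots of $m$, at $\infty$ and at the roots of $N$, and the indices there are $|a|$, $|c|$, $|a+nc|$ and $2$. The same holds for $\bar h$. Thus (b) follows from Lemma \ref{lem-criterion}. Part (c) is immediate.
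\end{proof}

\begin{Lem}\label{lem-rational}
Let $S\ni\infty$ be a separated set of $r$ points defined over $F_J$, where $|k_J|>6r^2$. Then $S\to S'$ for a separated set $S'\subset\PP^1(F_J)$ with $r\le|S'|\le2r$.
\end{Lem}

\begin{proof}
We describe a step that adds one point to $S$ and lowers the number of points not rational over $F_J$. At most $r$ steps are needed. So suppose that $S=S_0\sqcup T$ has at most $2r$ points, where $S_0$ is the set of $F_J$-rational points and $2\le n=|T|\le r$. Let $m\in\CO_{F_J}[x]$ be the monic polynomial with set of roots $T$.

Put $s=1$ if $n\equiv2\pmod p$, and $s=2$ otherwise. Then $s\not\equiv0,n\pmod p$, and
\[
\theta=x-s\,\frac{\bar m}{\bar m'}\in k_J(x)
\]
has degree $n$. It is separable, since $\theta'=1-s+s\bar m\bar m''/\bar m'^2$ is not zero. Indeed, for $s=2$ it equals $-1$ at the roots of $\bar m$, and for $s=1$ the polynomial $\bar m''$ has leading coefficient $n(n-1)=2$.

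The set $\bar S\cup\theta(\bar S)\cup\Br(\theta)$ has at most $6r$ elements. Hence there is a $w\in\CO_{F_J}$ such that $\theta(\bar w)$ lies outside it. In particular $\theta(\bar w)\ne\infty$, so $m'(w)$ is a unit. Let $\F_Q$ contain $k_J$ and the fiber of $\theta$ through $\bar w$. Choose positive integers $a,c$ with
\begin{equation}\label{eq-exponents}
(a,c)\equiv(-s,1)\pmod p,\qquad (a,c)\equiv(1,0)\pmod{Q-1},
\end{equation}
and put $u=w+am(w)/(cm'(w))$. In the notation of Lemma \ref{lem-move} we have $N(w)=0$, $\bar u=\theta(\bar w)$ and $\bar N=\bar m'\cdot(\theta-\bar u)$. Thus the roots of $\bar N$ are the $n$ distinct points of $\theta^{-1}(\bar u)$, and the lemma applies. As $h(T)=\{u\}$ and $h(\infty)=\infty$, we obtain
\[
S\to h(S_0)\cup\{u\}\cup h(N^{-1}(0)).
\]
By Lemma \ref{lem-move}(c), the three sets on the right reduce bijectively to $\bar S_0$, $\{\bar u\}$ and $\theta^{-1}(\bar u)$. These are disjoint by the choice of $w$ and by Lemma \ref{lem-move}(a). So the new set is separated and has $|S|+1$ points. It is defined over $F_J$. Since $h(w)\in F_J$, at most $n-1$ of its points are not $F_J$-rational.
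\end{proof}

\emph{From now on we fix $J$ and write $k=k_J$ and $q=|k|$.}

At the bottom of the tower there is no room to choose $u$ and $w$, and the ratio $a/c$ will be forced on us. The next lemma makes this ratio compatible with Lemma \ref{lem-move}(c). It changes a point at the primes dividing $q-1$ while leaving all reductions in $k$ untouched.

\begin{Lem}\label{lem-steer}
Let $j\in\{0,1\}$ and let $z\in\CO_{F_j}\setminus\{0,1\}$ be such that $\Tr_{F_j/\Q}(z)$ is a unit at $p$. Suppose that $j\le J$. There is a good polynomial $\tau\in\Q[x]$ such that $\tau(\Omega)\cup\Br(\tau)\subseteq\Omega$, the map $\bar\tau$ is the identity on $\PP^1(k)$, and $q-1$ divides the denominator of $\Tr_{F_j/\Q}(\tau(z))$.
\end{Lem}

\begin{proof}
Let $c>0$ satisfy $c\equiv-1-p\pmod{p^2}$ and be divisible by a high power of $q-1$. Put
\[
\sigma=-\frac1c,\qquad A=\sum_{i=0}^p\binom{\sigma}{i}(x-1)^i\in\Z_{(p)}[x],\qquad\tau_1=xA^c.
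\]
Since $A$ is a truncation of $x^\sigma$, the polynomial $\tau_1-1$ is divisible by $(x-1)^{p+1}$. We have $\tau_1'=A^{c-1}(A+cxA')$, so $A+cxA'$ is a constant multiple of $(x-1)^p$. Hence $\Br(\tau_1)\subseteq\Omega$, and $\tau_1$ fixes the points of $\Omega$.

From $\sigma\equiv1-p\pmod{p^2}$ we get
\[
\bar A=x-(x-1)^p=1+x-x^p,\qquad \bar A+\bar cx\bar A'=-(x-1)^p.
\]
So $\tau_1$ and $\bar\tau_1$ both have index $c$ at the roots of $A$ and of $\bar A$, index $p+1$ at $1$, index $pc+1$ at $\infty$, and no other ramification. By Lemma \ref{lem-criterion}, $\tau_1$ is good. The polynomial $\bar A$ is irreducible of odd degree $p$, so it has no root in $k$. Hence $\bar\tau_1$ is the identity on $\PP^1(k)$.

As a function of $\sigma$, the number $A(z)$ is a polynomial of degree $p$. Its absolute value at a prime above $\ell\mid q-1$ thus tends to infinity with $|\sigma|_\ell$. So we can choose $c$ such that $z_1=\tau_1(z)$ has absolute value greater than $1$ at all primes dividing $q-1$. Since $\bar z_1=\bar z$, the trace of $z_1$ is not zero.

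Let $e=1+i!$ with $i$ large. The map $x^e$ is good and is the identity on $\PP^1(k)$. It remains to show that $|\Tr(z_1^e)|_\ell\to\infty$ as $i\to\infty$, for each $\ell\mid q-1$; then $\tau=\tau_1^e$ will do. For $j=0$ this is clear. For $j=1$, fix a prime above $\ell$ and write the two conjugates of $z_1$ as $y$ and $\rho y$ with $|\rho|\le1$. Then $\Tr(z_1^e)=y^e(1+\rho^e)$. If $|\rho|<1$, then $\rho^e\to0$. If $|\rho|=1$, then $\rho^e\to\rho$, and $\rho\ne-1$ because $\Tr(z_1)\neq0$. As $|y|>1$, we are done.
\end{proof}

Put $V_0=\F_p$, and let $V_i$ be the kernel of the trace $k_i\to k_{i-1}$ for $i\ge1$. Then $k_j=V_0\oplus\dots\oplus V_j$.

\begin{Def}
An element of $k_j$ is \emph{regular in $k_j$} if all its $j+1$ components are non-zero.
\end{Def}

For $j\ge1$, let $y^*$ denote the conjugate of $y\in k_j$ over $k_{j-1}$. It is obtained by changing the sign of the last component. If $y$ is regular in $k_j$, then $y\notin k_{j-1}$, and $y+y^*$ is regular in $k_{j-1}$.

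\begin{Lem}\label{lem-delete}
Let $0\le j\le J$ and $\alpha\in\CO_{F_j}$. If $j=0$, assume that $\bar\alpha\ne0,1$ and put $Z=\F_p$. If $j\ge1$, assume that $\bar\alpha$ is regular in $k_j$ and put $Z=k_{j-1}\cup\{\bar\alpha,\bar\alpha^*\}$. Then there is a good $\beta\in F_j(x)$ with
\[
\beta(\Omega\cup\{\alpha\})\cup\Br(\beta)\subseteq\Omega,\qquad \bar\beta(y)=y\quad\text{for all }y\in k\setminus Z.
\]
\end{Lem}

\begin{proof}
We use induction on $j$.

\emph{The cases $j=0$ and $j=1$.} Let $m$ be the minimal polynomial of $\alpha$ over $\Q$, of degree $n=j+1$, and put
\[
s=\frac{m'(1)}{m(1)}=\Tr\Big(\frac1{1-\alpha}\Big)\in\Z_{(p)}.
\]
We first arrange that
\begin{equation}\label{eq-nondegenerate}
\bar s\ne0,n\qquad\text{and}\qquad x\bar m'-\bar s\bar m\ \text{ is separable.}
\end{equation}
For $j=0$ this is automatic. For $j=1$ we will only use that $\bar\alpha\notin\F_p$, so we are free to conjugate the problem by an element of $\PGL_2(\Z)$ permuting $\Omega$. Consider the coordinate $r=(x-\bar\alpha)/(x-\bar\alpha^*)$. Its values $r_0,r_1,r_\infty$ on $\Omega$ are distinct and non-zero, and our conjugations permute them up to a common factor. We have
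\[
\frac{x\bar m'-\bar s\bar m}{x\bar m}\,dx=\frac{dr}{r}-\frac{\bar s\,dr}{r-r_0}-\frac{(2-\bar s)\,dr}{r-r_\infty}
=-\frac{r^2-(1-\bar s)(r_0-r_\infty)r-r_0r_\infty}{r(r-r_0)(r-r_\infty)}\,dr.
\]
By the definition of $s$, one root of the last numerator is $r_1$. The other is $-r_0r_\infty/r_1$. If $\bar s=0$, the roots are $r_0$ and $-r_\infty$. If $\bar s=2$, they are $-r_0$ and $r_\infty$. So \eqref{eq-nondegenerate} holds provided that
\[
r_1\ne-r_0,\qquad r_1\ne-r_\infty,\qquad r_1^2\ne-r_0r_\infty.
\]
If two of the three values are opposite, we move them to the positions $0$ and $\infty$, and all three conditions hold. Otherwise only the last condition is in question. It cannot fail for all three choices of the value in position $1$, because the product of the three equations would read $1=-1$. This establishes \eqref{eq-nondegenerate}.

The map $\iota(x)=1/(1-x)$ permutes $\Omega$. Apply Lemma \ref{lem-steer} to $z=\iota(\alpha)$, and replace $\alpha$ by its image under $\iota^{-1}\circ\tau\circ\iota$. This changes neither $\bar m$ nor $\bar s$, and now $q-1$ divides the denominator of $s$. Write $s=-a/c$ in lowest terms. Then $p\nmid ac(a+nc)$ by \eqref{eq-nondegenerate}, and $a$ is prime to $q-1$. After multiplying $a$ and $c$ by a suitable integer prime to $p$, we have $(a,c)\equiv(1,0)\pmod{q-1}$.

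Lemma \ref{lem-move} applies with $u=0$, $h=x^am^c$ and $N=c(xm'-sm)$. Note that $N(1)=0$ and $\bar h(1)=1$. The good map $h/h(1)$ sends $\Omega\cup\{\alpha\}$ into $\Omega$, and its reduction is the identity on $k\setminus Z$. If $j=0$, its branch points lie in $\Omega$ and we are done. If $j=1$, then $N$ has a second root $w\in\Z_{(p)}$, with $\bar w\ne0,1$. It gives one more branch point $h(w)/h(1)\in\Z_{(p)}$, with reduction $\bar w$. We remove this point by the case $j=0$.

\emph{The case $j\ge2$.} Put $t=\bar\alpha+\bar\alpha^*$. It is regular in $k_{j-1}$, so it does not lie in $\F_p$. Let $m=x^2-e_1x+e_2$ be the minimal polynomial of $1/\alpha$ over $F_{j-1}$; then $\bar e_1/\bar e_2=t$. Choose positive $a,c$ as in \eqref{eq-exponents}, with $s=1$ and $Q=q$, and put $u=-ae_2/(ce_1)$. In the notation of Lemma \ref{lem-move},
\[
N(0)=0,\qquad\bar u=1/t,\qquad\bar N=x(x-2/t).
\]
So the lemma applies, and both roots of $N$ lie in $F_{j-1}$. The reduction of $g(x)=1/h(1/x)$ fixes every point of $\PP^1(k)$ other than $t$, $\bar\alpha$ and $\bar\alpha^*$. After renormalizing, $g$ fixes the points of $\Omega$ and
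\[
g(\Omega\cup\{\alpha\})\cup\Br(g)\subseteq\Omega\cup\{\alpha_1,\alpha_2\},
\]
where $\alpha_1,\alpha_2\in\CO_{F_{j-1}}$ reduce to $t$ and $t/2$.

By induction there is a map $\beta_1\in F_{j-1}(x)$ as in the lemma for $\alpha_1$. The element $t/2$ is regular in $k_{j-1}$. It differs from $t$, and from the conjugate of $t$ over $k_{j-2}$, in its $V_0$-component. Hence $\beta_1(\alpha_2)\in F_{j-1}$ still reduces to $t/2$. By induction again, there is a map $\beta_2$ for $\beta_1(\alpha_2)$. We take $\beta=\beta_2\circ\beta_1\circ g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-contract}]
Let $r=|S|$. Choose $J\ge3$ such that $S$ is defined over $F_J$ and $|k_{J-1}|>20r$. After applying Lemma \ref{lem-rational} and an element of $\PGL_2(\CO_{F_J})$, we may assume that
\[
S=\Omega\sqcup\{\alpha_1,\dots,\alpha_n\},\qquad\alpha_i\in\CO_{F_J},\quad n\le2r-3.
\]

We choose $t_1,\dots,t_n\in k$ such that the $2n$ elements $\bar\alpha_i\pm t_i$ are regular in $k$, lie outside $\bar S$, and are pairwise neither equal nor conjugate over $k_{J-1}$. This is done one index $i$ at a time. For $l<J$, let the $V_l$-component of $t_i$ differ from those of $\pm\bar\alpha_i$. For $l=2$, let it also be non-zero. This is possible because $|V_l|\ge3$ and $|V_2|\ge9$. It ensures that $\bar\alpha_i+t_i$ and $\bar\alpha_i-t_i$ are neither equal nor conjugate. It then suffices that their last components avoid $0$, the last components of $\bar\alpha_1,\dots,\bar\alpha_n$, and plus or minus the last components of the elements chosen earlier. This excludes at most $10n+2<|V_J|$ values of the last component of $t_i$.

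Now apply Lemma \ref{lem-move} with $m=x-\alpha_1$, with $u$ a lift of $\bar\alpha_1-t_1$, and with positive $a,c$ as in \eqref{eq-exponents} for $s=2$ and $Q=q$. The root of $\bar N$ is $2\bar\alpha_1-\bar u=\bar\alpha_1+t_1$. The effect is to replace $\alpha_1$ by two points of $F_J$ with reductions $\bar\alpha_1\pm t_1$. The other points of $S$ go to $F_J$-rational points with unchanged reductions. Repeat this for $i=2,\dots,n$ and renormalize. We obtain $S\to\Omega\cup T$, where $T\subset\CO_{F_J}$ reduces bijectively to the set of the $\bar\alpha_i\pm t_i$.

Finally, remove the points of $T$ one after another by Lemma \ref{lem-delete}, with $j=J$. Each removal sends the remaining points of $T$ to points of $F_J$ with the same reductions, so the process can be continued until only $\Omega$ is left.
\end{proof}

\section{Four branch points}\label{sec-main}

We now assemble the three maps and describe the resulting semistable model.

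\begin{proof}[Proof of Theorem A]
By the Semistable Reduction Theorem, $Y$ has a semistable $\CO_{K_0}$-model for some finite extension $K_0$ of $K$. If possible we take $K_0=K$. Proposition \ref{prop-fold} gives a cover $f_1$ over an extension $K_1/K_0$, and Proposition \ref{prop-interpolate} gives $c$, $\varpi$ and $h$. The cover $f_2=h\circ(cf_1)$ is tame and sends $D$ to $\infty$. Its branch locus satisfies
\[
\Br(f_2)\subseteq S\cup\{\varpi\},\qquad\text{where }S=\{0,\infty\}\cup\Br(h).
\]
By Theorem \ref{thm-contract} there is a good $\beta$ with $\beta(S)\cup\Br(\beta)\subseteq\Omega$. After permuting $\Omega$, we have $\beta(0)=0$. Put $\phi=\beta\circ f_2$ and $\lambda=\beta(\varpi)$. Then $\phi$ is tame and (a) holds. At every place $\varpi$ reduces to $0$, hence so does $\lambda$. Should $\lambda$ equal $0$, we replace it by $p$. This proves (b).

Everything is defined over $L=K_1F_J$ for some $J$. The extension $L/K_0$ has ramification index $4$ at the primes above $p$, which proves the last assertion.
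\end{proof}

Fix a place $v$, and let $W\subset R_v$ be the ring of Witt vectors of the residue field. Let $\CX$ be the stably marked $R_v$-model of $(\PP^1;0,\lambda,1,\infty)$. Its special fiber consists of two lines, carrying $\{0,\lambda\}$ and $\{1,\infty\}$, which meet in a node $xx'=\lambda$. Let $\CY$ be the normalization of $\CX$ in the function field of $Y_{\C_v}$ with respect to $\phi$.

\begin{Kor}\label{cor-main}
Let $\phi$ be as in Theorem A.
\begin{enumerate}[(a)]
\item The model $\CY$ is semistable.
\item There are an integer $e$ prime to $p$ and a tame admissible cover over $W[[\tau]]$, branched at most at $0,\tau^e,1,\infty$, whose fiber at $\tau=\lambda^{1/e}$ is $\CY\to\CX$. In particular, $\CY$ descends to $W[\lambda^{1/e}]$.
\item Identify $\C_v$ with $\C$. For a suitable system of loops, the monodromy permutations $\sigma_0,\sigma_\lambda,\sigma_1,\sigma_\infty$ of $\phi$ describe the special fiber of $\CY$ as follows. Its components correspond to the orbits of $\langle\sigma_0,\sigma_\lambda\rangle$ and the orbits of $\langle\sigma_1,\sigma_\infty\rangle$. Their genera are given by the Riemann--Hurwitz formula. A cycle of $\sigma_0\sigma_\lambda=(\sigma_1\sigma_\infty)^{-1}$ of length $l$ corresponds to a node of thickness $v(\lambda)/l$, which joins the two orbits containing the cycle.
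\end{enumerate}
\end{Kor}

\begin{proof}
By Theorem \ref{thm-helminck}, part (a) holds and $\CY\to\CX$ is a tame admissible cover. Let $e_1,\dots,e_n$ be its indices at the nodes, and let $e$ be their least common multiple.

We use the deformation theory of tame admissible covers (\cite{Wew}, extending \cite[Section 4]{HM}). It says that the universal deformation ring of the special fiber of $\CY\to\CX$ is
\[
W[[t,t_1,\dots,t_n]]\big/\big(t_1^{e_1}-t,\dots,t_n^{e_n}-t\big),
\]
where the deformed base is marked at $0,t,1,\infty$. Our cover is defined over a finite extension of $W$. It corresponds to a homomorphism with $t\mapsto\lambda$ and $t_i\mapsto\zeta_i(\lambda^{1/e})^{e/e_i}$, where $\zeta_i^{e_i}=1$. Since $p\nmid e_i$, we have $\zeta_i\in W$. So the homomorphism factors through $W[[\tau]]$ via $t\mapsto\tau^e$, $t_i\mapsto\zeta_i\tau^{e/e_i}$. This proves (b), and shows that the $i$-th node has thickness $v(\lambda)/e_i$.

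Setting $\tau=0$ gives an admissible cover over $W$ in which all nodes persist. Its fiber over $\C$ therefore has the same dual graph, genera and indices as the special fiber of $\CY\to\CX$. As $W[[\tau]]\otimes_W\C$ is a domain, this complex admissible cover lies in the closure of the component of the Hurwitz space that contains $\phi$. Topologically, it arises from $\phi$ by pinching a simple closed curve that separates $\{0,\lambda\}$ from $\{1,\infty\}$. For loops adapted to this curve we get (c).
\end{proof}

\begin{Rem}
Suppose that $Y$ is semistable over $K$ at the primes above $p$. By Theorem A, $\lambda$ can be taken in a tame extension of $K$. By Corollary \ref{cor-main}(b), the curve $Y_{\C_v}$ descends, together with a semistable model, to a tame extension of $W[1/p](\lambda)$. So $\lambda$ generates enough wild ramification to define the semistable model, and no more than is present in $K$.
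\end{Rem}

\section{Sharpness}\label{sec-sharp}

In this section we show that neither the number four nor the condition on $p$ can be improved. We also show that one cannot insist on covers of minimal degree.

\begin{Rem}
A curve that has a tame cover of $\PP^1$ with three branch points has good reduction over $\C_v$. Indeed, Theorem \ref{thm-helminck} applies with $\CX=\PP^1_{R_v}$, and an admissible cover of a smooth curve is smooth.
\end{Rem}

\begin{Ex}\label{ex-fermat}
The covers considered in \cite{Oss} for a plane quartic are the projections from a point of the curve. For these, Ossen's question has a negative answer in general.

Let $Y$ be the Fermat quartic over $\C_3$, which has good reduction $\bar Y$. Projection from a point $P\in Y$ reduces to projection from $\bar P$. The tangent to $\bar Y$ at a point $Q$ cuts out the divisor $3Q+F(Q)$, where $F$ is the Frobenius over $\F_9$. So the reduced projection ramifies at most at $\bar P$ and $F^{-1}(\bar P)$. All branch points therefore lie in two residue classes of the Gauss point, which is the point below the point of genus $3$. The Gauss point is thus not a vertex of the stably marked model of the branch locus, and the normalization of that model is not semistable.
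\end{Ex}

We turn to $p=2$. Schr\"oer observed that a tame map in characteristic $2$ gives a square root of the canonical bundle, and used this as an obstruction over imperfect fields (\cite[Theorem 6.1]{Sch}). We apply the same observation modulo $2$ over the valuation ring of $\C_2$.

\begin{proof}[Proof of Theorem B]
Let $a\in\C_2$ satisfy $0<v(a)<1$, for example $a=\sqrt2$. Consider the curve
\[
Y\colon\quad w^2=P(x)=\big(4x^3+(ax+1)^2\big)\prod_{i=1}^{2g-2}(1-8ix).
\]
Write $P=\prod_{i=1}^{2g+1}(1-\xi_ix)$, where $\xi_1,\xi_2,\xi_3$ are the roots of $\xi(\xi+a)^2=-4$. These three are distinct because $a^3\ne27$. They satisfy
\begin{equation}\label{eq-xi}
0<v(\xi_i)<2,\qquad v(\xi_i+a)=1-\tfrac12v(\xi_i)<1\qquad(i=1,2,3).
\end{equation}
The other $\xi_i$ are distinct non-zero multiples of $8$. So $P$ is separable and $Y$ has genus $g$.

The function $y=(w-ax-1)/2$ satisfies $y^2+(ax+1)y=G(x)$, where $G$ is an integral polynomial congruent to $x^3$ modulo $2$. This equation reduces to $y^2+y=x^3$. Let $A_0\subset\C_2(x)$ be the ring of the Gauss valuation. Then $A=A_0[y]$ is \'etale over $A_0$, and it is the valuation ring of a point $\eta\in Y^{\mathrm{an}}$ of Type II. The derivation $\partial=d/dx$ preserves $A$. Modulo $2$, its square is a derivation that kills $x$ and the constants. Since $A$ is \'etale over $A_0$, it follows that
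\begin{equation}\label{eq-second}
\partial^2(A)\subseteq2A.
\end{equation}

Suppose that $f\colon Y\to\PP^1$ is tame. After a change of coordinate on $\PP^1$, the point $f(\eta)$ is the Gauss point. Then $f\in A$. The residue field extension at $\eta$ is separable, so $\partial f\in A^\times$.

Near a ramification point of index $e$, the map $f$ is isomorphic to $t\mapsto t^e$. Hence all ramification indices are odd, and the divisor of $df$ is divisible by $2$. The same is true of the divisor $(2g-2)\infty$ of $dx/w$, and so of the divisor of $w\,\partial f$. The $2$-torsion of the Jacobian of $Y$ is generated by differences of Weierstrass points. Therefore
\[
w\,\partial f=\psi^2\prod_{i\in I}(1-\xi_ix)
\]
for a rational function $\psi$ and a subset $I\subseteq\{1,\dots,2g+1\}$. Since $P$ is a square, we may replace $I$ by its complement. So we may assume that $I$ contains at most one of $1,2,3$. The elements $w$, $\partial f$ and $1-\xi_ix$ are units of $A$, hence so is $\psi$. We obtain
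\[
\partial f\equiv\psi^2\,\frac{1+\xi x}{1+ax}\pmod{2A},\qquad\text{where }\xi\in\{0,\xi_1,\xi_2,\xi_3\}.
\]
Differentiating and using \eqref{eq-second} gives $\psi^2(\xi+a)/(1+ax)^2\in2A$, that is, $v(\xi+a)\ge1$. For $\xi=0$ this contradicts $v(a)<1$. Otherwise it contradicts \eqref{eq-xi}.
\end{proof}

\begin{Ex}
For $g=1$ the curve above is $y^2+axy+y=x^3$, with invariant $j=a^3(a^3-24)^3/(a^3-27)$. The condition $0<v(a)<1$ is equivalent to $0<v(j)<12$. So no elliptic curve in this range has a tame map to $\PP^1$ over $\C_2$. This applies to $y^2=x^3-x$, for which $v(j)=6$.
\end{Ex}

\begin{thebibliography}{DDMM23}
\small

\bibitem[Bel79]{Bel} G.~V.~Belyi, \emph{On Galois extensions of a maximal cyclotomic field}, Izv.\ Akad.\ Nauk SSSR Ser.\ Mat.\ 43 (1979).

\bibitem[Ber93]{Ber} V.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ.\ Math.\ IH\'ES 78 (1993).

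\bibitem[BR26]{BR} \emph{Belyi maps with bounded ramification and universal curves}, preprint, arXiv:2612.27302.

\bibitem[BW17]{BW} I.~Bouw and S.~Wewers, \emph{Computing $L$-functions and semistable reduction of superelliptic curves}, Glasgow Math.\ J.\ 59 (2017).

\bibitem[CTT16]{CTT} A.~Cohen, M.~Temkin and D.~Trushin, \emph{Morphisms of Berkovich curves and the different function}, Adv.\ Math.\ 303 (2016).

\bibitem[DDMM23]{DDMM} T.~Dokchitser, V.~Dokchitser, C.~Maistret and A.~Morgan, \emph{Arithmetic of hyperelliptic curves over local fields}, Math.\ Ann.\ 385 (2023).

\bibitem[Ful69]{Ful} W.~Fulton, \emph{Hurwitz schemes and irreducibility of moduli of algebraic curves}, Ann.\ of Math.\ 90 (1969).

\bibitem[HM82]{HM} J.~Harris and D.~Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent.\ Math.\ 67 (1982).

\bibitem[Hel18]{Hel} P.~A.~Helminck, \emph{Skeletal filtrations of the fundamental group of a non-archimedean curve}, arXiv:1808.03541.

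\bibitem[KLW20]{KLW} K.~Kedlaya, D.~Litt and J.~Witaszek, \emph{Tamely ramified morphisms of curves and Belyi's theorem in positive characteristic}, arXiv:2010.01130.

\bibitem[LM06]{LM} C.~Lehr and M.~Matignon, \emph{Wild monodromy and automorphisms of curves}, Duke Math.\ J.\ 135 (2006).

\bibitem[Liu02]{Liu} Q.~Liu, \emph{Algebraic Geometry and Arithmetic Curves}, Oxford University Press, 2002.

\bibitem[LL99]{LL} Q.~Liu and D.~Lorenzini, \emph{Models of curves and finite covers}, Compositio Math.\ 118 (1999).

\bibitem[Moc04]{Moc} S.~Mochizuki, \emph{Noncritical Belyi maps}, Math.\ J.\ Okayama Univ.\ 46 (2004).

\bibitem[Oss24]{Oss} O.~Ossen, \emph{Semistable reduction of covers of degree $p$}, dissertation, Universit\"at Ulm, 2024, arXiv:2404.16105.

\bibitem[Sa\"i97]{Sai} M.~Sa\"idi, \emph{Rev\^etements mod\'er\'es et groupe fondamental de graphe de groupes}, Compositio Math.\ 107 (1997).

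\bibitem[SZ13]{SZ} Z.~Scherr and M.~Zieve, \emph{Separated Belyi maps}, arXiv:1310.2555.

\bibitem[Sch02]{Sch} S.~Schr\"oer, \emph{The strong Franchetta conjecture in arbitrary characteristics}, arXiv:math/0203186.

\bibitem[SSW26]{SSW} M.~Schwegele, K.~Stern and S.~Wewers, \emph{Semistable reduction of smooth quartics}, arXiv:2606.13863.

\bibitem[SY20]{SY} Y.~Sugiyama and S.~Yasuda, \emph{Belyi's theorem in characteristic two}, Compositio Math.\ 156 (2020).

\bibitem[Wew99]{Wew} S.~Wewers, \emph{Deformation of tame admissible covers of curves}, in: Aspects of Galois Theory, London Math.\ Soc.\ Lecture Note Ser.\ 256, Cambridge University Press, 1999.

\bibitem[Zap09]{Zap} L.~Zapponi, \emph{On the Belyi degree(s) of a curve defined over a number field}, arXiv:0904.0967.

\end{thebibliography}

\end{document}
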